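\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Complex Hessian Equation in Big Cohomology Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(M,\om)$ be a compact connected K\"ahler manifold of dimension $n$ with $\int_M\om^n=1$. Fix $2\le k\le n$, and put $m=n-k$ and $dd^c=i\partial\bar\partial$. The complex Hessian equation asks for a representative $T$ of a class $\alpha\in H^{1,1}(M,\RR)$ with
\begin{equation}\label{eq:main}
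T^k\wedge\om^{m}=f\om^n .
\end{equation}
Yau \cite{Y} solved it for $k=n$ in K\"ahler classes. For $k<n$ and $\alpha=[\om]$, Hou \cite{H} solved it when the bisectional curvature is non-negative, and suggested developing the corresponding potential theory. The curvature assumption was removed by Hou--Ma--Wu \cite{HMW} and Dinew--Ko{\l}odziej \cite{DK}. The equation is now known to be solvable in every class containing a smooth $k$-positive form \cite{Sun,Sz}. These classes have recently been described by intersection numbers \cite{FZZ,CNX,FLZZ}, and classes on the boundary of their cone are studied in \cite{FLZZ2}.

\medskip
This paper treats all classes in which (\ref{eq:main}) has a weak subsolution. Write $S_j(\chi)=\chi^j\wedge\om^{n-j}/\om^n$ and $\Gamma_k=\{S_1,\dots,S_k>0\}$. A closed real $(1,1)$-current $T$ is \emph{$k$-positive} if it has measure coefficients and its density with respect to its total variation lies in $\Gb_k$. This means that its local potentials are $k$-subharmonic \cite{Bl,LN}. It is \emph{strictly} $k$-positive if $T-\ep\om$ is $k$-positive for some $\ep>0$, and its class is then called \emph{$k$-big}. We put
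$$\vol_k(\alpha)=\sup\Big\{\int_M T_{\ac}^k\wedge\om^m\ \Big|\ T\in\alpha \text{ is $k$-positive}\Big\},$$
where $T_\ac$ is the absolutely continuous part and $\sup\emptyset=0$.

For $k=n$, big classes are understood through Demailly's approximation of positive currents by currents with logarithmic poles along subvarieties \cite{D92,Bo,BEGZ}. For $k<n$ that method does not apply as it stands. The function $-|z|^{2-2n/k}$ is $k$-subharmonic, but it is neither quasi-plurisubharmonic nor exponentially integrable. We show that logarithmic poles suffice all the same.

A current $T=\theta+dd^c\psi$, with $\theta$ smooth, has \emph{analytic singularities} if $\psi$ is quasi-plurisubharmonic and the following holds. There are an analytic set $Z$ and a modification $\pi:X\to M$, biholomorphic over $M\setminus Z$, with $X$ compact K\"ahler, such that $\pi^*T=a+[E]$. Here $a$ is smooth and $E$ is an effective $\RR$-divisor with support $\pi^{-1}(Z)$.

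More generally, let $\pi:X\to M$ be any modification with $X$ compact K\"ahler, and $a$ a smooth closed real $(1,1)$-form on $X$. The pair $(\pi,a)$ is \emph{admissible} if $a\ge-C_0\pi^*\om$ for some $C_0$, and $a\in\Gb_k$ with respect to $\pi^*\om$ wherever $\pi^*\om>0$. It is a \emph{model} of $\alpha$ if in addition $\pi^*\alpha-[a]$ is the class of an effective $\RR$-divisor. We omit $\pi^*$ in intersection numbers.

\bigskip
Our main results are the two theorems below.

\begin{thm}\label{thm:1}
Let $\alpha$ be a $k$-big class.
\begin{enumerate}[(i)]
\item Every $k$-positive current in $\alpha$ is a weak limit of strictly $k$-positive currents in $\alpha$ with analytic singularities.
\item $\vol_k(\alpha)$ is finite, and is the supremum of $a^k\cdot\om^m$ over all models of $\alpha$.
\item If $f\in L^1(M)$, $f>0$ a.e.\ and $\int_Mf\om^n=\vol_k(\alpha)$, then $\alpha$ contains exactly one $k$-positive current $T$ with $T_\ac^k\wedge\om^m=f\om^n$.
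\end{enumerate}
Moreover, the $k$-big cone and the function $\vol_k$ depend on $\om$ only through its cohomology class.
\end{thm}

\begin{thm}\label{thm:2}
\begin{enumerate}[(i)]
\item If $\alpha,\beta$ are limits of classes of smooth $k$-positive forms, then
$$\vol_k(\alpha-\beta)\ge\alpha^k\cdot\om^m-k\,\alpha^{k-1}\cdot\beta\cdot\om^m .$$
\item The function $\vol_k$ is continuous on $H^{1,1}(M,\RR)$ and positive exactly on the $k$-big cone. On that cone it is $C^1$, and
$$\frac{d}{dt}\Big|_{t=0}\vol_k(\alpha+t\gamma)=k\lim_{j\to\infty}a_j^{k-1}\cdot\gamma\cdot\om^m$$
for any models $(\pi_j,a_j)$ of $\alpha$ with $a_j^k\cdot\om^m\to\vol_k(\alpha)$.
\item A class $\alpha$ contains a $k$-positive current if and only if $\alpha\cdot a^{k-1}\cdot\om^m\ge0$ for every admissible pair $(\pi,a)$.
\end{enumerate}
\end{thm}

The proofs turn on two propositions. The first produces currents with analytic singularities. The second bounds an arbitrary current by an intersection number.

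\begin{prop}\label{prop:A}
Let $(\pi,a)$ be a model of $\alpha$, let $t\ge0$, and let $f>0$ be a smooth function with
$$\int_Mf\om^n<a^k\cdot\om^m-kt\,a^{k-1}\cdot\om^{m+1}.$$
Then $\alpha-t[\om]$ contains a strictly $k$-positive current $T$ with analytic singularities and $S_k(T_\ac)\ge f$.
\end{prop}

\begin{prop}\label{prop:B}
Let $(\pi,a)$ be the model of a $k$-positive current in $\alpha$ with analytic singularities along $Z$. Then every $k$-positive current $T\in\alpha$ satisfies
$$\int_{M\setminus Z}T_\ac\wedge a^{k-1}\wedge\om^m\le\alpha\cdot a^{k-1}\cdot\om^m .$$
\end{prop}

For $k=n$, Theorem~\ref{thm:1} belongs to the classical theory \cite{D92,Bo,BEGZ}. Theorem~\ref{thm:2} then contains the transcendental Morse inequality and the duality of cones conjectured by Boucksom--Demailly--P\u{a}un--Peternell \cite{BDPP}, which Witt Nystr\"om \cite{WN} proved on projective manifolds. Our proof covers $k=n$, but we claim no priority for that case; what we put forward as new is the range $2\le k<n$. In that range, smooth approximation in the class $[\om]$ is due to Lu--Nguyen \cite{LN}.

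\medskip
Several ideas come from earlier work. Section~\ref{sec:morse} refines the method of Chiose \cite{Ch}, Xiao \cite{X} and Popovici \cite{P}, which combines Lamari's duality \cite{La} with an auxiliary equation. A duality of this kind with a constraint on $T_\ac$ is used for Hessian type equations in \cite{FLZZ}. The passage from a Morse inequality to differentiability and duality follows \cite{BDPP,BFJ}, and the exponential equation in Section~\ref{sec:unique} is Berman's device \cite{Be}, also used in \cite{LN}.

Two further points make the range $k<n$ accessible. First, we approximate $S_k$ by a polynomial of degree $n$ (compare \cite{CNX}), namely the $n$-Hessian operator on the product of $M$ with a torus. Its subsolutions are automatically quasi-plurisubharmonic. Second, Demailly's Bergman approximation turns out to preserve the nonlinear constraint on $T_\ac$, up to a small error.

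We do not study the regularity of the solution in Theorem~\ref{thm:1}(iii).

\medskip
Section~\ref{sec:prelim} collects facts on cones and currents. Section~\ref{sec:morse} proves the Morse estimate and Section~\ref{sec:reg} proves Proposition~\ref{prop:A}. Section~\ref{sec:vol} treats the volume, Section~\ref{sec:unique} the equation and the approximation theorem, and Section~\ref{sec:metric} the dependence on $\om$.

\section{Preliminary}\label{sec:prelim}

Let $e_l$ be the $l$-th elementary symmetric function. We use the following standard facts, valid in every dimension \cite{G,CNS}.
\begin{itemize}
\item $\Gamma_l$ is an open convex cone. The function $S_l^{1/l}$ is concave on it, has positive definite derivative, and vanishes on its boundary.
\item Deleting one eigenvalue maps $\Gamma_l$ into $\Gamma_{l-1}$.
\item (\emph{Maclaurin}) $S_{l+1}\le S_l^{(l+1)/l}$ on $\Gamma_l$.
\item (\emph{G{\aa}rding}) $\chi_1\wedge\dots\wedge\chi_l\wedge\om^{n-l}\ge\prod_iS_l(\chi_i)^{1/l}\,\om^n$ for $\chi_i\in\Gb_l$.
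\end{itemize}
We also use the min-max principle: if $\chi/\om\le\chi'/\om'$ as quotients of Hermitian forms, then the ordered eigenvalues satisfy the same inequality.

Let $\lambda\in\RR^n$ be the eigenvalues of $\chi$. For $1\le C<\infty$, let $(\lambda,C^{(j)})$ be $\lambda$ followed by $j$ entries equal to $C$. Define
$$\Gamma^C=\{\chi\mid(\lambda,C^{(m)})\in\Gamma_n\},\qquad
P_C(\chi)=\frac{e_n(\lambda,C^{(m)})}{\binom nkC^m}=\sum_{j=0}^mc_jC^{-j}S_{k+j}(\chi).$$
The $c_j>0$ depend only on $n$ and $k$, and $c_0=1$. Put $\Gamma^\infty=\Gamma_k$ and $P_\infty=S_k$. In all cases $\Gamma^C$ is open and convex, $P_C^{1/n}$ is concave on it, and $P_C$ vanishes on its boundary. Increasing the eigenvalues preserves $\Gamma^C$ and increases $P_C$.

\begin{lem}\label{lem:cone}
\begin{enumerate}[(a)]
\item There is $\delta=\delta(n,k,C)>0$ such that $\chi+t\om\in\Gamma^C$ and $P_C(\chi+t\om)\ge P_C(\chi)+\delta t^n$ for $\chi\in\Gb^C$ and $0<t\le1$.
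\item If $C<\infty$ and $\chi\in\Gamma^C$, then $\chi\in\Gamma_k$ and $\chi>-mC\om$.
\item Each compact subset of $\Gamma_k$ lies in $\Gamma^C$ for all large $C$.
\item For every $B$ there is $c_B$, independent of $C$, such that $S_k\ge\min\{B,\,P_C-c_BC^{-k/n}\}$ on $\Gamma^C$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By G{\aa}rding's inequality the polynomial $t\mapsto P_C(\chi+t\om)$ has non-negative coefficients. Its leading coefficient is a positive constant.

(b) Delete from $(\lambda,C^{(m)})$ either the last $m$ entries or $n-1$ entries of $\lambda$.

(c) As a polynomial in $C$, $e_l(\lambda,C^{(m)})$ has leading term $\binom mlC^l$ if $l\le m$, and $C^me_{l-m}(\lambda)$ if $m<l\le n$.

(d) Put $x_j=C^{-j}e_{k+j}(\lambda,C^{(j)})>0$. For $j<m$ and $l=k+j$, Maclaurin's inequality gives
$$x_{j+1}=x_j+C^{-j-1}e_{l+1}(\lambda,C^{(j)})\le x_j+c\,C^{-k/l}x_j^{(l+1)/l}.$$
If $S_k\le B$, induction on $j$ gives $P_C\le S_k+c_BC^{-k/n}$.
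\end{proof}

\begin{lem}\label{lem:trunc}
Given $C\in[1,\infty]$ and $C_0,B,\ep>0$, the following holds for all large $N$. If $\lambda\in\Gb^C$, $\lambda_i\ge-C_0$ and $\lambda_i^*=\min(\lambda_i,N)+\ep$, then $\lambda^*\in\Gamma^C$ and $P_C(\lambda^*)\ge\min\{P_C(\lambda),B\}$.
\end{lem}
\begin{proof}
Assume $\ep\le1$, and suppose the claim fails for $\lambda^l$ and $N_l\to\infty$. Pass to a subsequence along which $f_l=\min\{P_C(\lambda^l),B\}$ converges and each $\lambda^l_i$ converges in $[-C_0,\infty]$. Fix a large $j$. For all sufficiently large $l$ we have $f_l\le f_j+\delta(\ep/2)^n$, and $\min(\lambda_i^l,N_l)+\ep\ge\lambda_i^j+\ep/2$ for every $i$. This contradicts Lemma~\ref{lem:cone}(a).
\end{proof}

\begin{lem}\label{lem:tangent}
Let $\chi\in\Gamma^C$, and let $b$ be positive definite, or only $b\in\Gamma_k$ if $C=\infty$. Let $0<f<P_C(\chi)$ and $\tau=(P_C(\chi)-f)/(DP_C(\chi)b)$. Then $\chi-\tau b\in\Gamma^C$ and $P_C(\chi-\tau b)\ge f$.
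\end{lem}
\begin{proof}
By G{\aa}rding's inequality, $s\mapsto P_C(\chi-sb)$ is convex as long as $\chi-sb\in\Gamma^C$. So it stays above its tangent at $0$, which is at least $f$ on $[0,\tau]$. In particular the segment cannot reach $\partial\Gamma^C$.
\end{proof}

\medskip
We use the following existence theorem \cite{Sun,Sz}. On a compact K\"ahler manifold, let $a$ be a smooth closed form with values in $\Gamma_l$, and let $g>0$ be smooth with the same integral as $S_l(a)$. Then there is a smooth $\varphi$, unique up to a constant, with $a+dd^c\varphi\in\Gamma_l$ and $S_l(a+dd^c\varphi)=g$.

\begin{prop}\label{prop:solve}
Let $a$ be smooth and closed with values in $\Gamma^C$, and let $g>0$ be smooth with $\int g\,\om^n=\int P_C(a)\,\om^n$. Then there is a smooth $\varphi$ with $a+dd^c\varphi\in\Gamma^C$ and $P_C(a+dd^c\varphi)=g$.
\end{prop}
\begin{proof}
Only $C<\infty$ needs an argument. Let $(A,\om_A)$ be a flat torus of complex dimension $m$. Apply the theorem with $l=n$ to $a+C\om_A$ on $(M\times A,\om+\om_A)$. By uniqueness, the solution with supremum zero is invariant under $A$.
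\end{proof}

\medskip
Let $R$ be $\Gb_k$ if $C=\infty$, and the cone of semipositive forms if $C<\infty$. Let $f\ge0$ be continuous, or only integrable if $C=\infty$. The sets
$$K_x=\{\chi\in\Gb^C\mid P_C(\chi)\ge f(x)\}$$
are closed and convex, and $K_x+R\subset K_x\subset R-c\,\om$ for a constant $c$. A \emph{$(C,f)$-current} is a closed real $(1,1)$-current $T$ with measure coefficients such that $T_\ac(x)\in K_x$ a.e.\ and the density of the singular part lies in $R$. Every such current is $k$-positive. If $C<\infty$, it also satisfies $T\ge-mC\om$.

For a real $(n-1,n-1)$-form $G$, write $\langle G,\chi\rangle=G\wedge\chi/\om^n$. Let $\cG$ be the set of smooth $G$ that are positive on $R\setminus\{0\}$ at every point. It is a convex cone, open for the $C^0$ norm. It contains $\om^{n-1}$, because $|\chi|\le nS_1(\chi)$ on $\Gb_2$. For $G\in\cG$ put $h_f(G)(x)=\inf_{K_x}\langle G,\cdot\rangle$.

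\begin{lem}\label{lem:dual}
A closed real $(1,1)$-current $T$ with measure coefficients is a $(C,f)$-current if and only if $\int T\wedge G\ge\int h_f(G)\,\om^n$ for all $G\in\cG$.

A sequence of $(C,f)$-currents with bounded classes has a subsequence converging weakly to a $(C,f)$-current. If $C=\infty$, the same holds for $(\infty,f_j)$-currents with $f_j\to f$ in $L^1$.
\end{lem}
\begin{proof}
Necessity is clear. Conversely, multiplying $G$ by positive functions gives $T\wedge G\ge h_f(G)\om^n$ as measures. Separate the absolutely continuous and singular parts, and let $G$ run through a countable dense subset of $\cG$. It remains to see that the resulting half-spaces cut out $K_x$ and $R$. A functional that strictly separates a point from one of these sets is non-negative on $R$, and it still separates after we add a small multiple of $\om^{n-1}$. This proves the criterion.

The mass of a $(C,f)$-current is bounded in terms of its class, and the criterion passes to weak limits. For $C=\infty$, note that $h_f=f^{1/k}h_1$.
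\end{proof}

The potential $u$ of a $k$-positive current $\theta+dd^cu$ satisfies $\Delta u\ge-c$. Hence $u$ is bounded above and lies in $W^{1,1}$. We need a form of Kato's inequality.

\begin{lem}\label{lem:kato}
Let $T_i=\theta+dd^cu_i$, $i=1,2$, be $k$-positive, and let $s>0$. Put $w=s^{-1}\log(e^{su_1}+e^{su_2})$, $p_i=e^{s(u_i-w)}$ and
$$Y=p_1T_{1,\ac}+p_2T_{2,\ac}+s\,p_1p_2\,i\partial(u_1-u_2)\wedge\bar\partial(u_1-u_2).$$
If $G$ is smooth on an open set and non-negative on $\Gb_k$, then $(\theta+dd^cw)\wedge G\ge Y\wedge G$ there. In particular $\int_MS_k(Y)\,\om^n\le\vol_k([\theta])$.
\end{lem}
\begin{proof}
We have $T_i\wedge G\ge T_{i,\ac}\wedge G$. Mollify $u_i$ in a chart. Since $du_i\in L^1$, Friedrichs' commutator lemma gives $(\theta+dd^cu_{i,\ep})\wedge G\ge g_{i,\ep}$, where $g_{i,\ep}\to T_{i,\ac}\wedge G$ in $L^1_{loc}$. Apply the chain rule to the mollified functions and let $\ep\to0$, using Fatou's lemma for the gradient term. This proves the inequality.

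Letting $G$ vary, we see that $\theta+dd^cw$ is $k$-positive and that its absolutely continuous part lies in $Y+\Gb_k$. The last assertion follows.
\end{proof}

\section{Morse estimate}\label{sec:morse}

For a $(1,1)$-class $x$ on $M$, or on a modification of $M$, put
$$\mathbf P_C(x)=\sum_{j=0}^mc_jC^{-j}\,x^{k+j}\cdot\om^{m-j},\qquad \mathbf P_\infty(x)=x^k\cdot\om^m .$$

\begin{prop}\label{prop:morse}
Let $a,b$ be smooth closed forms with $a\in\Gamma^C$ and $b>0$, or only $b\in\Gamma_k$ if $C=\infty$. Let $f>0$ be smooth with
\begin{equation}\label{eq:cond}
\int_Mf\om^n<\mathbf P_C(a)-D\mathbf P_C(a)\,b .
\end{equation}
Then $[a-b]$ contains a $(C,f)$-current.
\end{prop}
\begin{proof}
Put $H(G)=\int h_f(G)\om^n$. We claim that
\begin{equation}\label{eq:test}
\int_M(a-b)\wedge G\ge H(G)\qquad\text{if } G\in\cG \text{ and } dd^cG=0 .
\end{equation}
The function $q=\langle G,b\rangle$ is smooth and positive. Define $\kappa$ by $\int(f+\kappa q)\om^n=\mathbf P_C(a)$. By (\ref{eq:cond}),
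$$\kappa\int q\,\om^n>D\mathbf P_C(a)b>0 .$$
Proposition~\ref{prop:solve} gives $a_\varphi=a+dd^c\varphi\in\Gamma^C$ with $P_C(a_\varphi)=f+\kappa q$. Put $r=DP_C(a_\varphi)b>0$, so that $\int r\,\om^n=D\mathbf P_C(a)b$. By Lemma~\ref{lem:tangent}, $a_\varphi-(\kappa q/r)\,b\in K_x$ at each point $x$. Thus
$$\langle G,a_\varphi\rangle\ge h_f(G)+\kappa q^2/r .$$
Integrating, and using $dd^cG=0$ and the Cauchy--Schwarz inequality, we get
$$\int a\wedge G\ge H(G)+\kappa\,\frac{(\int q\,\om^n)^2}{\int r\,\om^n}\ge H(G)+\int b\wedge G .$$
This proves (\ref{eq:test}).

Give the smooth real $(n-1,n-1)$-forms the $C^0$ norm. On $\cG$ the function $H$ is concave and locally bounded, hence continuous. So $\{(G,s)\mid G\in\cG,\ s<H(G)\}$ is open and convex. By (\ref{eq:test}) it misses the linear subspace $\{(G,\int(a-b)\wedge G)\mid dd^cG=0\}$. The Hahn--Banach theorem gives a continuous functional $T(G)-\sigma s$ that is positive on the first set and zero on the second. Taking $G=\om^{n-1}$ shows that $\sigma>0$, so we may assume $\sigma=1$.

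Now $T$ is a current with measure coefficients and $T\ge H$ on $\cG$. The current $T-(a-b)$ annihilates all $dd^c$-closed forms. These include the harmonic forms and the $(n-1,n-1)$-parts of exact forms. Hence $T$ is closed and lies in $[a-b]$, and Lemma~\ref{lem:dual} finishes the proof.
\end{proof}

For finite $C$, the lower bound in Lemma~\ref{lem:cone}(b) lets us work with the degenerate form $\pi^*\om$.

\begin{prop}\label{prop:morse2}
Let $C<\infty$, and let $\pi:X\to M$ be a modification with $X$ compact K\"ahler. Let $a,b$ be smooth closed forms on $X$, with $b\ge0$ and with $a\in\Gb^C$ with respect to $\pi^*\om$ wherever $\pi^*\om>0$. If $f>0$ is smooth on $M$ and satisfies (\ref{eq:cond}), then $\pi_*[a-b]$ contains a $(C,f)$-current.
\end{prop}
\begin{proof}
Let $\tilde\om$ be a K\"ahler form on $X$, and put $\om_0=\pi^*\om$ and $\om_\eta=\om_0+\eta\tilde\om$. Fix $\ep>0$ and take $N$ from Lemma~\ref{lem:trunc}. At a point where $\om_0>0$, truncating the eigenvalues of $a$ gives a form $a^*\in\Gamma^C$ with $a^*\le a+\ep\om_0$ and $a^*\le(N+\ep)\om_0$. The second inequality implies
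$$\frac{a^*+(N+\ep)\eta\tilde\om}{\om_\eta}\ge\frac{a^*}{\om_0}.$$
By the min-max principle, continuity and Lemma~\ref{lem:cone}(a), the form
$$a'=a+\ep\om_0+(N+\ep)\eta\tilde\om+\eta\om_\eta$$
lies in $\Gamma^C$ with respect to $\om_\eta$ on all of $X$.

Choose $\ep$ small and then $\eta$ small. Condition (\ref{eq:cond}) holds on $(X,\om_\eta)$ for $a'$, $b+\eta\tilde\om$ and $f\circ\pi$. Proposition~\ref{prop:morse}, which does not use the normalization of the volume, gives a $(C,f\circ\pi)$-current $T$ with respect to $\om_\eta$ in $[a'-b-\eta\tilde\om]$.

Put $T'=T+mC\eta\tilde\om$. Then $T'+mC\om_0=T+mC\om_\eta\ge0$. Since $\om_0\le\om_\eta$, the eigenvalues of $T'_\ac$ with respect to $\om_0$ are at least those of $T_\ac$ with respect to $\om_\eta$. Hence $\pi_*T'$ is a $(C,f)$-current on $M$. Its class tends to $\pi_*[a-b]$ as $\eta\to0$ and then $\ep\to0$, and we conclude by Lemma~\ref{lem:dual}.
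\end{proof}

\section{Regularization}\label{sec:reg}

We first show that a Bergman metric dominates a harmonic mean of the curvature of its weight. The use of H\"ormander's estimate here is in the spirit of Berndtsson \cite{Bn}.

\begin{lem}\label{lem:berg}
Let $\Phi$ be plurisubharmonic near the closure of a ball $B\subset\CC^n$, with $dd^c\Phi\ge c\,dd^c|y|^2$ for some $c>0$. Let $A(y)$ be the matrix of $(dd^c\Phi)_\ac$, and let $\mathcal K$ be the Bergman kernel, on the diagonal, of the norm $\int_B|g|^2e^{-\Phi}$. If $\mathcal K(z)>0$, there is an absolutely continuous probability measure $\mu_z$ on $B$ such that
$$\big(\partial_i\partial_{\bar j}\log\mathcal K\big)(z)\ge\Big(\int_BA^{-1}\,d\mu_z\Big)^{-1}.$$
\end{lem}
\begin{proof}
By H\"ormander's estimate, the minimal solution of $\bar\partial u=F$, for a closed $(0,1)$-form $F$, satisfies $\int|u|^2e^{-\Phi}\le\int|F|_A^2e^{-\Phi}$ (see \cite{D82}). For $F\in L^2(e^{-\Phi})$ this follows from the smooth case by mollifying $\Phi$, since the mollified Hessians are at least $c$ and tend to $A$ a.e.

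Let $k_z$ be the reproducing kernel at $z$, normalized to have norm one, and put $d\mu_z=|k_z|^2e^{-\Phi}dy$. Let $\ell$ be a complex affine function with $\ell(z)=0$. For holomorphic $g$ we have $(g,\bar\ell k_z)=(\ell g,k_z)=0$. So $\bar\ell k_z$ is the minimal solution of $\bar\partial u=k_z\bar\partial\bar\ell$, and
$$\|\ell k_z\|^2=\|\bar\ell k_z\|^2\le\int|\partial\ell|_A^2\,d\mu_z .$$
On the other hand,
$$\partial_V\partial_{\bar V}\log\mathcal K(z)=\sup_{g(z)=0}\frac{|\partial_Vg(z)|^2}{\mathcal K(z)\|g\|^2}\ge\frac{|\partial\ell(V)|^2}{\|\ell k_z\|^2}.$$
Combine the two inequalities and take the supremum over $\ell$.
\end{proof}

\begin{prop}\label{prop:reg}
Let $C\in[1,\infty]$, let $f>0$ be continuous, and let $T$ be a $(C,f)$-current with $T\ge-C_0\om$ for some $C_0>0$. For every $\ep>0$, the class $[T]+\ep[\om]$ contains a $(C,f)$-current with analytic singularities.
\end{prop}
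\begin{proof}
We prove this with $5\ep$ in place of $\ep$, for $\ep\le1$. The construction is that of \cite{D92}; what is new is the verification of the constraint.

Take $N\ge C_0$ from Lemma~\ref{lem:trunc}, with $B=\max f$. Choose $D\ge\max(2C_0,2N^2/\ep)$. Then
\begin{equation}\label{eq:D}
\frac{D\lambda}{\lambda+D}\ge\min(\lambda,N)-\ep\qquad(\lambda\ge-C_0).
\end{equation}
Put $\eta=\ep/(2D)$. Choose finitely many coordinate balls $B_j''\Subset B_j'\Subset B_j$, each relatively compact in its chart, so that the $B_j''$ cover $M$. Take them so small that, for $y,z\in B_j$, we have $\om(z)\le(1+\eta)\om(y)$ as matrices and $|f(y)-f(z)|\le\delta\ep^n$. Here $\delta$ is the constant of Lemma~\ref{lem:cone}(a).

Write $T=\theta+dd^c\varphi$, and $\theta+D\om=dd^c\rho_j$ near $\overline{B_j}$. For a large integer $p$, let $\mathcal K_j$ be the Bergman kernel of $B_j$ with weight $p(\varphi+\rho_j)$, and put
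$$w_j=p^{-1}\log\mathcal K_j-\rho_j .$$
An orthonormal basis of the Bergman space generates the multiplier ideal of $p\varphi$ on $B_j$ \cite{Db}. This is a coherent ideal on $M$; let $Z$ be its zero set.

\smallskip
\emph{The constraint.} Fix $z\in B_j\setminus Z$, and use linear coordinates in which $\om(z)$ is the identity. Let $A(y)$ be the matrix of $T_\ac+D\om$. For positive matrices $Q$ we have $Q^{-1}\ge2D-D^2Q$. So Lemma~\ref{lem:berg} gives
\begin{equation}\label{eq:avg}
(\theta+dd^cw_j)(z)\ge\Big(\int A^{-1}d\mu_z\Big)^{-1}-D\ge\int\big(D-D^2A^{-1}\big)\,d\mu_z .
\end{equation}
Let $\lambda_i$ be the eigenvalues of $T_\ac(y)$ with respect to $\om(y)$. The eigenvalues of $A(y)$ are at least $(\lambda_i+D)/(1+\eta)$. By (\ref{eq:D}), those of the last integrand are at least
$$\frac{D\lambda_i}{\lambda_i+D}-\frac{\eta D^2}{\lambda_i+D}\ge\min(\lambda_i,N)-2\ep .$$
By Lemma~\ref{lem:trunc}, the integrand plus $3\ep$ lies in $\Gamma^C$ and has $P_C\ge f(y)$. By Lemma~\ref{lem:cone}(a), the integrand plus $4\ep$ lies in $K_z$. Since $K_z$ is closed and convex, (\ref{eq:avg}) yields
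\begin{equation}\label{eq:loc}
(\theta+4\ep\om+dd^cw_j)(z)\in K_z .
\end{equation}

\emph{Gluing.} Let $U\subset B_j$ be open and $L\subset U$ compact. On $L$, the Bergman kernels of $U$ and $B_j$ are comparable, with a constant independent of the plurisubharmonic weight. This is the usual localization: cut off a holomorphic function on $U$, and correct it by H\"ormander's estimate with the additional weight $2n\log|y-z|+|y|^2$. Locally on $B_i\cap B_j$, the function $\rho_i-\rho_j$ is the real part of a holomorphic function. Hence
$$|w_i-w_j|\le c/p\quad\text{on }\big(\overline{B_i'}\cap\overline{B_j'}\big)\setminus Z,$$
with $c$ independent of $p$.

Take smooth functions $\tau_j$ equal to $0$ on $B_j''$ and to $-1$ near $\partial B_j'$. Let $\psi$ be the regularized maximum, with parameter $1/p$, of the functions $w_j+(c+3)\tau_j/p$ on $B'_j$. The $j$-th function does not contribute near $\partial B_j'$. So $\psi$ is quasi-plurisubharmonic on $M$ and smooth off $Z$. The form $dd^c\psi$ dominates a convex combination of the Hessians of the contributing functions. For large $p$, (\ref{eq:loc}) therefore gives $\theta+5\ep\om+dd^c\psi\in K_z$ at every $z\notin Z$.

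Finally, let $\pi:X\to M$ be a composition of blow-ups with smooth centers over $Z$ that makes the multiplier ideal invertible. Then $X$ is K\"ahler. If $s$ is a local generator of the ideal on $X$, each $\mathcal K_j\circ\pi$ is $|s|^2$ times a smooth positive function. The regularized maximum commutes with adding a common function. Thus $\psi\circ\pi-p^{-1}\log|s|^2$ is smooth, and the singularities are analytic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
Choose $\ep>0$ so small that the assumed inequality persists when $f$, $a$, $t$ are replaced by $f+\ep$, $a+\ep\pi^*\om$, $t+3\ep$. By Lemma~\ref{lem:trunc}, applied with $\ep/2$, the eigenvalues of $a+\ep\pi^*\om$ dominate points of a fixed compact subset of $\Gamma_k$. By Lemma~\ref{lem:cone}(c), this form lies in $\Gamma^C$ for all large finite $C$.

Since $\mathbf P_C\to\mathbf P_\infty$, Proposition~\ref{prop:morse2} applies for large $C$, with $b=(t+3\ep)\pi^*\om$. After adding the direct image of the effective divisor of the model, we obtain
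\begin{equation}\label{eq:half}
\text{a $(C,f+\ep)$-current in $\alpha-(t+2\ep)[\om]$, for every large finite $C$.}
\end{equation}
It is bounded below by $-mC\om$. For large $C$ it is an $(\infty,f)$-current, by Lemma~\ref{lem:cone}(d). Apply Proposition~\ref{prop:reg} with $C=\infty$, and add $\ep\om$.
\end{proof}

\section{Volume}\label{sec:vol}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
Let $\theta+dd^c\psi$ be the current with analytic singularities, and write $T=\theta+dd^cu$, with $u,\psi\le-1$. On $M\setminus Z$ the form $G=a^{k-1}\wedge\om^m$ is smooth, closed and non-negative on $\Gb_k$. For $N>0$ put $w=\log(e^u+e^{\psi-N})$, so that $\psi-N\le w\le0$. By Lemma~\ref{lem:kato},
$$(\theta+dd^cw)\wedge G\ge e^{u-w}\,T_\ac\wedge G\quad\text{on }M\setminus Z .$$

Let $\zeta$ be smooth, convex and non-decreasing, with $\zeta=0$ on $(-\infty,-1]$ and $\zeta(0)=1$. The function $\zeta_\ep=\zeta(\ep\psi)$ has compact support in $M\setminus Z$, and $dd^c\zeta_\ep\ge-c\ep\om$. Integration by parts gives
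\begin{align*}
\int\zeta_\ep e^{u-w}\,T_\ac\wedge G&\le\int\zeta_\ep\,\theta\wedge G+\int w\,dd^c\zeta_\ep\wedge G\\
&\le\int\zeta_\ep\,\theta\wedge G+c\ep\int(N-\psi)\,\om\wedge G .
\end{align*}
The last integral is finite, because $G$ is smooth on $X$ and $\psi\circ\pi$ is integrable there. Let $\ep\to0$ and then $N\to\infty$.
\end{proof}

\begin{lem}\label{lem:bound}
If $\alpha$ has a smooth representative $\theta\le c\,\om$ with $c>0$, then every model of $\alpha$ satisfies $0\le a^j\cdot\om^{n-j}\le c^j$ for $j\le k$.
\end{lem}
\begin{proof}
The closed $(n-1,n-1)$-form $a^{j-1}\wedge\pi^*\om^{n-j}$ is semipositive, and $\pi^*\alpha-[a]$ is effective. Hence $a^j\cdot\om^{n-j}\le\alpha\cdot a^{j-1}\cdot\om^{n-j}\le c\,a^{j-1}\cdot\om^{n-j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}(ii) and Theorem~\ref{thm:2}]
Let $v(\alpha)$ be the supremum of $a^k\cdot\om^m$ over the models of $\alpha$, and $0$ if there are none. It is finite by Lemma~\ref{lem:bound}, and homogeneous of degree $k$. Taking direct images shows that $v\le\vol_k$.

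\smallskip
\emph{Step 1: first variation of $v$.} Let $\|\gamma\|$ be the least $t$ such that the harmonic representative of $\gamma$ lies between $-t\om$ and $t\om$. If $(\pi,a)$ is a model of $\alpha$ and $t=\|\gamma\|$, then $a'=a+\pi^*(\gamma+t\om)$ is a model of $\alpha+\gamma+t[\om]$. By Proposition~\ref{prop:A},
$$v(\alpha+\gamma)\ge a'^k\cdot\om^m-kt\,a'^{k-1}\cdot\om^{m+1}.$$
Expand the right side, using $0\le\gamma+t\om\le2t\om$, G{\aa}rding's inequality and Lemma~\ref{lem:bound}. We get
\begin{equation}\label{eq:var}
v(\alpha+\gamma)\ge a^k\cdot\om^m+k\,a^{k-1}\cdot\gamma\cdot\om^m-c\|\gamma\|^2 ,
\end{equation}
and also $|a^{k-1}\cdot\gamma\cdot\om^m|\le c\|\gamma\|$. The constant $c$ is independent of the model, and uniform for $\alpha,\gamma$ in bounded sets. In particular $v$ is locally Lipschitz on all of $H^{1,1}(M,\RR)$.

Suppose $v(\alpha)>0$, and take models with $a_j^k\cdot\om^m\to v(\alpha)$. Let $\ell$ be any limit point of the functionals $\gamma\mapsto a_j^{k-1}\cdot\gamma\cdot\om^m$. Then (\ref{eq:var}) gives
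\begin{equation}\label{eq:support}
v(\alpha+\gamma)\ge v(\alpha)+k\,\ell(\gamma)-c\|\gamma\|^2 .
\end{equation}
Taking $\gamma=t\alpha$, with small $t$ of both signs, we find
\begin{equation}\label{eq:orth}
\ell(\alpha)=v(\alpha).
\end{equation}

\emph{Step 2: $\vol_k(\alpha)=v(\alpha)$ when $v(\alpha)>0$.} Let $T\in\alpha$ be $k$-positive, and let $g>0$ be smooth with $\int g\,\om^n=1$. Proposition~\ref{prop:A} gives currents in $\alpha$ with analytic singularities whose models satisfy $S_k(a_j)\ge(1-1/j)\,v(\alpha)\,g$. Then $a_j^k\cdot\om^m\to v(\alpha)$. By Proposition~\ref{prop:B} and G{\aa}rding's inequality,
$$\int S_k(T_\ac)^{1/k}S_k(a_j)^{1-1/k}\om^n\le\alpha\cdot a_j^{k-1}\cdot\om^m .$$
By (\ref{eq:orth}) the right side tends to $v(\alpha)$. Hence
$$\int S_k(T_\ac)^{1/k}g^{1-1/k}\om^n\le v(\alpha)^{1/k}.$$
By Fatou's lemma this extends to every probability density $g$. Take $g$ proportional to $\min\{S_k(T_\ac),N\}$ and let $N\to\infty$. We obtain $\int S_k(T_\ac)\om^n\le v(\alpha)$.

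\smallskip
\emph{Step 3: $\vol_k=v$ everywhere.} Suppose $T\in\alpha$ and $T-\ep\om$ is $k$-positive. The set of $t\ge0$ with $v(\alpha+t[\om])>0$ is open in $[0,\infty)$ and contains all large $t$. On it, Step 2 applied to $T+t\om$ gives $v(\alpha+t[\om])\ge\ep^k$. So the set is also closed, and $v(\alpha)>0$. Conversely, $v(\alpha)>0$ implies that $\alpha$ is $k$-big, by Proposition~\ref{prop:A}.

If $\alpha$ contains any $k$-positive current, then $\vol_k(\alpha)\le\vol_k(\alpha+t[\om])=v(\alpha+t[\om])$ for $t>0$. Let $t\to0$. This proves $\vol_k=v$, hence Theorem~\ref{thm:1}(ii) and the first sentence of Theorem~\ref{thm:2}(ii). Theorem~\ref{thm:2}(i) now follows from Proposition~\ref{prop:morse} with $C=\infty$, and continuity.

\smallskip
\emph{Step 4: differentiability.} Given two $k$-big classes, add the currents provided by Proposition~\ref{prop:A} with constant $f$. Since $S_k^{1/k}$ is superadditive, this shows that $v^{1/k}$ is concave on the $k$-big cone. By (\ref{eq:support}), it is touched from below at each point by a smooth function. A concave function with this property is differentiable, and hence $C^1$. It follows that $k\ell=Dv(\alpha)$ for every limit point $\ell$. This proves Theorem~\ref{thm:2}(ii).

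\smallskip
\emph{Step 5: duality.} Suppose $\alpha$ contains a $k$-positive current, and let $(\pi,a)$ be admissible. The class $\alpha+\ep[\om]$ has a model $(\pi',a')$. On a modification dominating $\pi$ and $\pi'$,
$$(\alpha+\ep[\om])\cdot a^{k-1}\cdot\om^m\ge a'\cdot a^{k-1}\cdot\om^m\ge0 .$$
Let $\ep\to0$.

Conversely, suppose $\alpha$ satisfies all the inequalities but contains no $k$-positive current. By Lemma~\ref{lem:dual}, the number $t_0=\inf\{t\mid\alpha+t[\om]\text{ is $k$-big}\}$ is positive. The function $y(t)=v(\alpha+t[\om])$ vanishes at $t_0$ and is positive for $t>t_0$. For such $t$, let $k\ell_t$ be the derivative of $v$ at $\alpha+t[\om]$. By assumption $\ell_t(\alpha)\ge0$, so (\ref{eq:orth}) gives
$$y(t)=\ell_t(\alpha)+t\,\ell_t([\om])\ge t\,y'(t)/k .$$
Thus $t^{-k}y(t)$ is non-increasing on $[t_0,\infty)$, which is absurd.
\end{proof}

For $k=2$ the result is explicit: \emph{the $2$-big classes are exactly the sums $\beta+[E]$, where $\beta^2\cdot\om^{n-2}>0$, $\beta\cdot\om^{n-1}>0$ and $E$ is an effective $\RR$-divisor.} Indeed, by the Hodge index theorem the form $x\cdot y\cdot\om^{n-2}$ has exactly one positive direction on every modification. So $\beta-\ep[\om]$ satisfies Theorem~\ref{thm:2}(iii) for small $\ep$. Conversely, take a model with $a^2\cdot\om^{n-2}>0$ and put $\beta=\pi_*[a]$. The class $\pi^*\beta-[a]$ is orthogonal to all pull-backs, so $\beta^2\cdot\om^{n-2}\ge a^2\cdot\om^{n-2}$ and $\beta\cdot\om^{n-1}=a\cdot\om^{n-1}>0$.

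\section{Existence and uniqueness}\label{sec:unique}

Let $\alpha=[\theta]$ be $k$-big and $V=\vol_k(\alpha)$. Let $\mathcal P$ be the set of $u\in L^1$ such that $\theta+dd^cu$ is $k$-positive and $\int u\,\om^n=0$. It is convex, compact in $L^1$, and uniformly bounded above. Write $S(u)=S_k((\theta+dd^cu)_\ac)$.

\begin{proof}[Proof of Theorem~\ref{thm:1}(iii)]
Choose smooth $f_j>0$ with $\int f_j\om^n<V$ and $f_j\to f$ in $L^1$. Proposition~\ref{prop:A} gives strictly $k$-positive $(\infty,f_j)$-currents in $\alpha$ with analytic singularities. By Lemma~\ref{lem:dual}, a subsequence converges to a $k$-positive current $T$ with $S_k(T_\ac)\ge f$. Equality holds a.e., because $\int f\om^n=V$.

Let $u_1,u_2\in\mathcal P$ be two solutions, and let $Y$ be as in Lemma~\ref{lem:kato}. By concavity $S_k(Y)\ge f$, and the inequality is strict where $d(u_1-u_2)\ne0$. Since $\int S_k(Y)\om^n\le V$, we get $d(u_1-u_2)=0$ a.e. As $u_1-u_2\in W^{1,1}$, this gives $u_1=u_2$.
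\end{proof}

Denote the solution by $u_f\in\mathcal P$. By compactness and uniqueness, $f\mapsto u_f$ is continuous in $L^1$. By construction, each $u_f$ is a limit of potentials of strictly $k$-positive currents with analytic singularities.

\begin{proof}[Proof of Theorem~\ref{thm:1}(i)]
It suffices to show that the functions $u_f$ are dense in $\mathcal P$.

We first note a comparison principle. Let $u_1,u_2$ be potentials of $k$-positive currents in $\alpha$, with $\int S(u_1)\om^n=V$ and $u_1\ne u_2$ a.e. Letting $s\to\infty$ in Lemma~\ref{lem:kato} and using Fatou's lemma, we get
\begin{equation}\label{eq:comp}
\int_{\{u_2>u_1\}}S(u_2)\,\om^n\le\int_{\{u_2>u_1\}}S(u_1)\,\om^n .
\end{equation}

Let $u\in\mathcal P$. Since $u$ is upper semicontinuous, there is a smooth $h\ge u$ as close to $u$ in $L^1$ as we like. For $\beta>0$, consider the continuous self-map of $\mathcal P$ given by
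$$w\longmapsto u_{F(w)},\qquad F(w)=Ve^{\be ta(w-h)}\Big/\int e^{\beta(w-h)}\om^n .$$
It has a fixed point by Schauder's theorem. Adding a constant to it, we obtain $w_\beta$ with
$$S(w_\beta)=e^{\beta(w_\beta-h)},\qquad\int S(w_\beta)\,\om^n=V .$$
In particular $\int(w_\beta-h)_+\,\om^n\le V/\beta$.

Fix a potential $\psi\le h$ of a $k$-positive current in $\alpha$ with $S(\psi)\ge c>0$. For $0<\ep<1$ and $\ep'\in[\ep,2\ep]$, put $u'=(1-\ep)u+\ep\psi-\ep'$. Then $u'\le h-\ep$ and $S(u')\ge c\ep^k$. Take $\beta$ so large that $e^{-\beta\ep}<c\ep^k$, and choose $\ep'$ so that $u'\ne w_\beta$ a.e. On $\{u'>w_\beta\}$ we have $S(w_\beta)<e^{-\beta\ep}<S(u')$. By (\ref{eq:comp}) this set has measure zero. Thus
$$u'\le w_\beta\le h+(w_\beta-h)_+ .$$
Both bounds can be made arbitrarily close to $u$ in $L^1$. Since $w_\beta$ differs from some $u_f$ by a constant, the proof is complete.
\end{proof}

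\section{Change of the K\"ahler metric}\label{sec:metric}

It remains to prove the last assertion of Theorem~\ref{thm:1}. Let $\om_s$, $0\le s\le1$, be the segment joining two K\"ahler forms in $[\om]$. Fix $\alpha$ and a finite $C$. Let $W_C(s)$ be the supremum of the constants $\kappa>0$ such that $\alpha$ contains a $(C,\kappa)$-current with respect to $\om_s$, and $0$ if there is none. We claim that $W_C$ is finite and that
\begin{equation}\label{eq:quad}
W_C(s')\ge W_C(s)-c\,|s-s'|^2 ,
\end{equation}
with $c$ independent of $s$ and $s'$.

Let $0<\kappa<W_C(s)$ and $0<\ep\le1$. Proposition~\ref{prop:reg} gives a model $(\pi,a)$ of $\alpha+\ep[\om]$ with $a\in\Gamma^C$ with respect to $\pi^*\om_s$, off the poles, and with $\mathbf P_C(a)\ge\kappa$. The form $e=a+mC\pi^*\om_s$ is semipositive. By Lemma~\ref{lem:bound} with $k=n$, all the numbers $e^j\cdot\om^{n-j}$ are bounded independently of $s$, $\ep$ and the model. In particular $\kappa$ is bounded.

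We have $\om_{s'}\le(1+\tau)\om_s$ with $\tau=c|s-s'|$. Put
$$a'=(1+\tau)e-mC\pi^*\om_{s'},\qquad b=\tau e .$$
The eigenvalues of $a'$ with respect to $\pi^*\om_{s'}$ are at least those of $a$ with respect to $\pi^*\om_s$. Also $[a'-b]=[a]$. The polynomial $\mathbf P_C$ does not depend on $s$, and Taylor's formula gives
$$\mathbf P_C(a')-D\mathbf P_C(a')\,b\ge\mathbf P_C(a)-c\tau^2\ge\kappa-c\tau^2 .$$
By Proposition~\ref{prop:morse2}, for $0<\kappa'<\kappa-c\tau^2$ the class $\alpha+\ep[\om]$ contains a $(C,\kappa')$-current with respect to $\om_{s'}$. Letting $\ep\to0$ and using Lemma~\ref{lem:dual} proves (\ref{eq:quad}).

Exchanging $s$ and $s'$ in (\ref{eq:quad}) shows that $W_C$ has derivative zero, so $W_C(0)=W_C(1)$.

Now suppose that $0<\kappa<\vol_k(\alpha)$ for the metric $\om_0$. By (\ref{eq:half}) with $t=0$ and $f=\kappa$, we have $W_C(1)=W_C(0)>\kappa$ for all large $C$. Letting $C\to\infty$ in Lemma~\ref{lem:cone}(d), we get $\vol_k(\alpha)\ge\kappa$ for the metric $\om_1$. By symmetry the two volume functions agree. By Theorem~\ref{thm:2}(ii), so do the two $k$-big cones. \qed

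\end{document}
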